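# Elliptic measure is absolutely continuous on almost every hyperplane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=-\operatorname{div}A\nabla$ have real measurable coefficients that are uniformly elliptic, or degenerate like an $A_2$ weight. We assume no symmetry and no regularity in any direction. We prove that, for almost every $h$, the elliptic measure of the half-space $\{t>h\}$ is mutually absolutely continuous with Lebesgue measure. Moreover, the Poisson kernel is an $A_\infty$ weight in the joint variable $(x,h)$. The $A_\infty$ theorems of Hofmann–Kenig–Mayboroda–Pipher and Hofmann–Le–Morris are the translation-invariant case, and our proof does not use the Kato square root estimate. For a fixed half-space, we show that an $L^1$ Carleson condition on $t\,\partial_tA$ implies $A_\infty$ in every dimension, and that no $L^q$ Carleson condition with $q>1$ does.

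## 1. Introduction

Let $d=n+1\ge2$ and write $X=(x,t)\in\mathbb R^n\times\mathbb R$. Let $L=-\operatorname{div}A\nabla$, where $A$ is a real measurable matrix on $\mathbb R^d$ satisfying

$$A(X)e\cdot e\ge\Lambda^{-1}\mu(X)|e|^2,\qquad |A(X)e|\le\Lambda\mu(X)|e|\qquad(e\in\mathbb R^d) \tag{1}$$

for a weight $\mu\in A_2(\mathbb R^d)$. Our results are new already for $\mu\equiv1$. Constants are *structural* if they depend only on $d,\Lambda,[\mu]_{A_2}$. Let $\omega_h^X$ be the elliptic measure of $\Omega_h=\{t>h\}$, viewed as a measure on $\mathbb R^n$.

### Known results

The basic question is when $\omega_0$ is absolutely continuous. Its quantitative form, $\omega_0\in A_\infty$, gives solvability of the $L^p$ Dirichlet problem for some $p<\infty$. Caffarelli–Fabes–Kenig [CFK] and Modica–Mortola [MM] showed that $\omega_0$ can be singular. Positive results have therefore assumed structure on $A$.

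* **Coefficients independent of $t$.** The $A_\infty$ property is due to Jerison–Kenig [JK] for symmetric $A$. Without symmetry it is due to Kenig–Koch–Pipher–Toro [KKPT] for $n=1$ and to Hofmann–Kenig–Mayboroda–Pipher [HKMP] for all $n$. Hofmann–Le–Morris [HLM] added a weight $\mu(x)$. An antisymmetric part in BMO, which we do not treat, is allowed in [HLMP]. For $n\ge2$, these non-symmetric results rest on the solution of the Kato problem [AHLMT] and its extensions.
* **Carleson conditions.** Kenig–Pipher [KP] proved $A_\infty$ when $t|\nabla A|$ satisfies an $L^2$ Carleson condition, the DKP condition. Fefferman–Kenig–Pipher [FKP] proved stability under Carleson perturbations. David–Gloria–Qi–Mayboroda [DGQM] obtained further examples from periodic homogenization.
* **Conditions on $\partial_tA$ alone.** Ulmer proved $A_\infty$ when $t|\partial_tA|\lesssim1$ and $\int_0^\infty\|\partial_tA(\cdot,t)\|_\infty dt<\infty$. For $n=1$ he weakened this to an $L^1$ Carleson condition. See [U] and the references there.

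### New results

The main theorem assumes only (1).

**Theorem A.** *For almost every $h\in\mathbb R$, the measure $\omega_h^X$ and Lebesgue measure are mutually absolutely continuous.*

*Quantitatively, let $R_0=Q_0\times(h_0,h_0+\ell)$ be a cube, let $x_0$ be the centre of $Q_0$, and put $X_0=(x_0,h_0+5\ell)$. Then*
$$K(x,h)=\frac{d\omega_h^{X_0}}{dx}(x)$$
*is an $A_\infty$ weight on $R_0$ with structural constants. In particular, for structural $\theta,C>0$,*

$$\frac1{|R_0|}\iint_{R_0}\Big[(|Q_0|K)^{1+\theta}+(|Q_0|K)^{-\theta}\Big]\,dx\,dh\le C. \tag{2}$$

If $A$ and $\mu$ do not depend on $t$, then $\omega_h^{X_0}=\omega_0^{X_0-he_d}$. By Harnack's inequality, (2) then says that $\omega_0\in A_\infty(dx)=A_\infty(\mu)$. This is the $A_\infty$ theorem of [HKMP] and [HLM]. So $t$-independence is needed there only to make every hyperplane a typical one. The examples in [KKPT] show that $\theta$ can be arbitrarily small.

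**Corollary B.** *Assume (1). Elliptic measure and surface measure are mutually absolutely continuous*

1. *on almost every translate of any bounded Lipschitz domain;*
2. *on the ball of radius $r$ about any given point, for almost every $r>0$.*

For a fixed half-space, suppose that $\mu=\mu(x)$ and that $A$ is locally absolutely continuous in $t>0$. Put
$$a(x,t)=\operatorname*{ess\,sup}_{|Y-(x,t)|<t/2}\ \frac{t\,|\partial_tA(Y)|}{\mu(Y)},$$
and consider the condition

$$\sup_Q\frac1{|Q|}\int_0^{\ell(Q)}\!\!\int_Q a(x,t)^q\,\frac{dx\,dt}t<\infty. \tag{$\mathrm C_q$}$$

Condition $(\mathrm C_1)$ is Ulmer's. Condition $(\mathrm C_2)$ is the DKP condition with the tangential derivatives removed, so it is the obvious candidate for a common generalization of [HKMP] and [KP].

**Theorem C.** *Let $n\ge1$.*

1. *Condition $(\mathrm C_1)$ implies $\omega_0\in A_\infty(dx)=A_\infty(\mu)$.*
2. *There is a symmetric uniformly elliptic $A\in C^\infty(\Omega_0)$ that satisfies $(\mathrm C_q)$ for every $q>1$ and has $\omega_0\perp dx$.*

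As in [HLM, §5.5], part 1 gives solvability of the $L^p_\mu$ Dirichlet problem for some $p<\infty$.

The exceptional set and the averaging in Theorem A are both unavoidable.

**Proposition D.** *Among symmetric uniformly elliptic matrices:*

1. *for each compact null set $H\subset\mathbb R$, there is one with $\omega_h\perp dx$ for all $h\in H$;*
2. *there is one with $\omega_h\notin A_\infty$ for every $h\in\mathbb R$.*

### Method

Theorem 3.1 says that every operator (1) acts on its solutions like a constant matrix, up to errors whose squares satisfy a Carleson packing condition over all locations and scales in $\mathbb R^d$. It is an analogue for operators of Dorronsoro's theorem [D] for functions. By Fubini's theorem, every operator then satisfies a weak DKP condition on average over parallel hyperplanes.

The matrices $J_R$ below, their subadditivity, and the use of Caccioppoli's inequality to control fluxes come from stochastic homogenization, in the work of Armstrong, Smart, Kuusi and Mourrat [AS, AKM, AK]. We replace their probabilistic hypotheses by the observation that $J_R$ is a submartingale in the space variable. Section 4 adapts the integration by parts of [KP] and applies it to $\log u$.

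For smooth symmetric $A$, Hadamard's variational formula gives an $L^2$ bound for $K$, much as the Rellich identity does in [JK]. Without symmetry it controls only the product of the kernels of $L$ and $L^*$. We do not use it.

## 2. Notation and standard facts

Cubes have sides parallel to the axes, and $\ell(R)$ is the side length. Let $\mathcal D_k(R)$ be the $k$-th generation of dyadic subcubes of $R$, and $\mathcal D(R)=\bigcup_{k\ge0}\mathcal D_k(R)$. We write $\operatorname{avg}_k$ for the average over $R'\in\mathcal D_k(R)$. Implicit constants are structural unless stated otherwise.

Put $(f)_R=|R|^{-1}\int_Rf$, $\sigma=1/\mu$, $\mu_R=(\mu)_R$ and $\sigma_R=(\sigma)_R$. Thus $1\le\mu_R\sigma_R\le[\mu]_{A_2}$. For vector fields let $\langle F,G\rangle_R=(\mu F\cdot G)_R$, with norm $\|F\|_R$. By Cauchy–Schwarz,

$$(|F|)_R\lesssim\mu_R^{-1/2}\|F\|_R,\qquad (|AF|)_R\lesssim\mu_R^{1/2}\|F\|_R. \tag{3}$$

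For a cube $Q\subset\mathbb R^n$ with centre $x_Q$, put $X_{Q,h}=(x_Q,h+\ell(Q))$.

Facts (F1)–(F4) below are classical [CFMS, FKS, FJK]. For non-symmetric matrices and half-spaces see [HLM, §§2, 5.1–5.3], where they are derived without using $t$-independence.

**(F1)** The weighted Poincaré inequality holds. Solutions satisfy the Caccioppoli and Harnack inequalities, and Hölder estimates with a structural exponent $\alpha\in(0,1)$. For each $s>0$, a solution in $R$ satisfies $\sup_{\frac34R}|u|^s\le C_s\,(\mu|u|^s)_R/\mu_R$.

**(F2)** Each $\omega_h^X$ is a probability measure, and $X\mapsto\omega_h^X(E)$ is a solution. For bounded continuous $f$, the function $\int f\,d\omega_h^X$ is the unique bounded solution in $C(\overline{\Omega_h})$ with boundary values $f$.

**(F3)** $\omega_h^{(y,h+s)}(\{x:|x-y|\ge r\})\lesssim(s/r)^\alpha$. Consequently $\omega_h^Y(Q)\gtrsim1$ for $Y\in\frac12Q\times(h,h+\ell(Q)]$.

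**(F4)** If $Y\in\Omega_h$ lies outside $4Q\times(h,h+\ell(Q))$, then for Borel $E\subset Q$,
$$\omega_h^Y(2Q)\lesssim\omega_h^Y(Q),\qquad \omega_h^Y(E)\approx\omega_h^{X_{Q,h}}(E)\,\omega_h^Y(Q).$$

We also use the following criterion of Coifman and Fefferman [CF].

**(F5)** Let $\nu\ne0$ be a finite Borel measure on a cube $R_0$. Suppose that for each $\eta>0$ there is $c(\eta)>0$ such that $\nu(E)\ge c(\eta)\nu(R)$ for all cubes $R\subset R_0$ and Borel sets $E\subset R$ with $|E|\ge\eta|R|$. Then $\nu$ has a density $K\in A_\infty(R_0)$. That is,
$$(K^{1+\theta})_R\le C(K)_R^{1+\theta},\qquad (K^{-\theta})_R\le C(K)_R^{-\theta}\qquad(R\subset R_0),$$
where $\theta,C>0$ depend only on $c(\cdot)$ and the dimension.

By $\omega_h\in A_\infty$ we mean that $\omega_h^{X_{Q,h}}$ has a density in $A_\infty(Q)$, uniformly in $Q$.

## 3. Every operator is nearly constant at most locations and scales

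Let $\mathcal S(R)$ be the space of gradients of solutions $u\in W^{1,2}_\mu(R)$. By Poincaré's inequality it is closed for $\|\cdot\|_R$. Put $\|\phi\|_{\alpha,R}=\sup_R|\phi|+\ell(R)^\alpha[\phi]_{C^\alpha(R)}$.

**Theorem 3.1.** *To each cube $R\subset\mathbb R^d$ one can assign a constant matrix $B_R$ and a number $0\le\beta(R)\lesssim1$ with the following properties.*

**(a)** $|B_R|\lesssim\mu_R$ *and* $B_Re\cdot e\gtrsim\mu_R|e|^2$.

**(b)** *If $F\in\mathcal S(R)$ and $\phi$ is supported in $\frac12R$, then*
$$\big|(\phi\,(A-B_R)F)_R\big|\lesssim\beta(R)\,\mu_R^{1/2}\,\|\phi\|_{\alpha,R}\|F\|_R.$$

**(c)** *For each unit vector $e$ there is $F\in\mathcal S(R)$ with $\|F\|_R\lesssim\mu_R^{1/2}$ and $|(\phi\,(F-e))_R|\lesssim\beta(R)\|\phi\|_{\alpha,R}$ for all $\phi$.*

**(d)** *For every cube $R_0$,* $\ \sum_{R\in\mathcal D(R_0)}\beta(R)^2|R|\lesssim|R_0|$.

### 3.1. A matrix submartingale

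For $\xi=(p,q)\in\mathbb R^d\times\mathbb R^d$, let $F_{R,\xi}$ be the orthogonal projection of $f_\xi=\mu^{-1}(q-A^Tp)$ onto $\mathcal S(R)$. Thus

$$\langle F_{R,\xi},F\rangle_R=q\cdot(F)_R-p\cdot(AF)_R\qquad(F\in\mathcal S(R)). \tag{4}$$

Define a symmetric $2d\times2d$ matrix by $J_R\xi\cdot\xi'=\langle F_{R,\xi},F_{R,\xi'}\rangle_R$. By (4),

$$J_R\xi=\big(-(AF_{R,\xi})_R,\ (F_{R,\xi})_R\big). \tag{5}$$

Since $\|F_{R,\xi}\|_R\le\|f_\xi\|_R$,

$$0\le J_R\xi\cdot\xi\lesssim\mu_R|p|^2+\sigma_R|q|^2. \tag{6}$$

Solutions restrict to solutions. So (4) gives $\operatorname{avg}_k\langle F_{R',\xi},F_{R,\xi}\rangle_{R'}=\|F_{R,\xi}\|_R^2$, and hence

$$\operatorname{avg}_k\|F_{R',\xi}-F_{R,\xi}\|_{R'}^2=(\operatorname{avg}_kJ_{R'}-J_R)\,\xi\cdot\xi. \tag{7}$$

In particular $J_R\le\operatorname{avg}_1J_{R'}$.

Let $N_R=\operatorname{diag}(\mu_R^{-1/2}\mathrm{Id},\,\mu_R^{1/2}\mathrm{Id})$ and $|M|_R=|N_RMN_R|$, using the Hilbert–Schmidt norm. Define

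$$\delta_k(R)^2=|\operatorname{avg}_kJ_{R'}-J_R|_R+\big(\operatorname{avg}_k|J_{R'}-J_R|_R\big)^2,\qquad \beta(R)=\sum_{k\ge1}2^{-\alpha k}\delta_k(R). \tag{8}$$

These quantities are bounded, by (6). Multiplying $A$ and $\mu$ by a constant conjugates all the $J_R$ by one diagonal matrix and leaves (8) unchanged. So we may normalize $\mu_R=1$ on any one cube.

The next lemma allows an error term, which is needed only in Section 6.

**Lemma 3.2.** *Let $R_0$ be a cube in $\mathbb R^m$ and $\mu\in A_2(\mathbb R^m)$. Let $(J_R)_{R\in\mathcal D(R_0)}$ be any symmetric matrices satisfying (6) and*
$$N_R(\operatorname{avg}_1J_{R'}-J_R)N_R\ge-\rho_R\,\mathrm{Id},$$
*where $\rho_R\ge0$ and $\sum_{R'\in\mathcal D(R)}\rho_{R'}|R'|\le M|R|$ for all $R$. Then*
$$\sum_{R\in\mathcal D(R_0)}\delta_k(R)^2|R|\lesssim k^2(1+M)|R_0|.$$

*Proof.* Normalize $\mu_{R_0}=1$. Let $\mathcal F$ be the maximal cubes $S\in\mathcal D(R_0)$ with $\mu_S+\sigma_S>2(1+[\mu]_{A_2})$. Their total volume is at most $|R_0|/2$. Let $\mathcal T$ be the cubes contained in no member of $\mathcal F$. It suffices to bound the sum over $\mathcal T$, since we can then repeat the argument in each $S\in\mathcal F$ and sum a geometric series. On $\mathcal T\cup\mathcal F$ we have $\mu_R\approx\sigma_R\approx1$.

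Define $Z_j=J_S$ on each $S\in\mathcal F$ of generation at most $j$, and $Z_j=J_R$ on each $R\in\mathcal T$ of generation $j$. Then $|Z_j|\lesssim1$. Let $\mathbb E_j$ denote averaging over the cubes of generation $j$, and put $\Delta_j=\mathbb E_jZ_{j+1}-Z_j$.

On $R\in\mathcal T$ of generation $j$ we have $\Delta_j\ge-C\rho_R\mathrm{Id}$, so $|\Delta_j|\le\operatorname{tr}\Delta_j+C\rho_R$. Elsewhere $\Delta_j=0$. The sum of the integrals $\int\operatorname{tr}\Delta_j$ telescopes, and
$$\int|Z_{j+1}-Z_j|^2=\int\big(|Z_{j+1}|^2-|Z_j|^2-2\operatorname{tr}(Z_j\Delta_j)\big).$$
Therefore

$$\sum_j\int_{R_0}\big(|\Delta_j|+|Z_{j+1}-Z_j|^2\big)\lesssim(1+M)|R_0|. \tag{9}$$

Let $R\in\mathcal T$ have generation $j$. Let $U_R$ be the union of the cubes $S\in\mathcal F$ inside $R$ of generation at most $j+k$. If $R'\in\mathcal D_k(R)$ lies outside $U_R$, then $Z_{j+k}=J_{R'}$ on $R'$. Over the cubes $R'$ inside one such $S$, the average of $|J_{R'}|$ is $\lesssim\mu_S+\sigma_S\lesssim1$, by (6). Hence
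$$\delta_k(R)^2|R|\lesssim|U_R|+\sum_{i=j}^{j+k-1}\int_R\big(|\Delta_i|+k|Z_{i+1}-Z_i|^2\big).$$
Each $S$ occurs in at most $k$ of the sets $U_R$. Summing over $R\in\mathcal T$ and using (9) proves the lemma. ∎

### 3.2. Proof of Theorem 3.1

Part (d) follows from Lemma 3.2 with $\rho=0$, because $\beta^2\lesssim\sum_k2^{-\alpha k}\delta_k^2$.

For the other parts normalize $\ell(R)=\mu_R=1$, and write $\beta=\beta(R)$ and $\delta_k=\delta_k(R)$. Expanding $\phi=\mathbb E_1\phi+\sum_{k\ge2}(\mathbb E_k-\mathbb E_{k-1})\phi$ gives, for $G\in L^1(R)$,

$$\Big|\int_R\phi\,G\Big|\lesssim\|\phi\|_{\alpha,R}\sum_{k\ge1}2^{-\alpha k}\sum_{R'\in\mathcal D_k(R)}\Big|\int_{R'}G\Big|. \tag{10}$$

If $\phi$ is supported in $\frac12R$, start the expansion at $\mathbb E_2\phi$. Then only the terms with $k\ge2$ and $R'\subset\frac12R$ are needed.

**Step 1: $F_{R,\xi}$ is weakly close to its mean.** By (5), (7) and Cauchy–Schwarz,
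$$\operatorname{avg}_k\big|(F_{R,\xi})_{R'}-(F_{R,\xi})_R\big|\le\operatorname{avg}_k(|F_{R,\xi}-F_{R',\xi}|)_{R'}+\operatorname{avg}_k|(J_{R'}-J_R)\xi|\lesssim\delta_k|\xi|.$$
So (10) gives

$$\Big|\int_R\phi\,\big(F_{R,\xi}-(F_{R,\xi})_R\big)\Big|\lesssim\beta\,|\xi|\,\|\phi\|_{\alpha,R}. \tag{11}$$

**Step 2: the mean can be prescribed.** For a cube $R'$ and a vector $e$, let $G=G_{R',e}\in\mathcal S(R')$ be the gradient of the solution with boundary values $e\cdot X$. Test the equation with the difference between this solution and $e\cdot X$. Together with (3), this gives

$$(G)_{R'}=e,\qquad e\cdot(AG)_{R'}=(AG\cdot G)_{R'}\approx\|G\|_{R'}^2\approx\mu_{R'}|e|^2. \tag{12}$$

Taking $\xi=(0,q)$ and $F=G_{R,q}$ in (4) shows that $\|F_{R,(0,q)}\|_R\gtrsim|q|$. So the lower right block of $J_R$ is $\gtrsim\mathrm{Id}$. By (5) and (6), for any $p$ and $e$ there is a unique $q$ with $(F_{R,(p,q)})_R=e$. It is linear in $(p,e)$, and $|q|\lesssim|p|+|e|$.

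Taking $p=0$ and using (11) proves (c). Taking $e=0$ defines a matrix $B$ by $q=B^Tp$, with $|B|\lesssim1$.

**Step 3: a projection with mean zero is small in the interior.** Fix a unit vector $p$ and let $\xi=(p,B^Tp)$. Write $F_{R,\xi}=\nabla w$ with $\int_Rw=0$. By construction $(\nabla w)_R=0$.

Let $r=d/(1-\alpha)$. Bogovskiĭ's theorem [B] gives a vector field $\phi\in W_0^{1,r}(R)$ with
$$\operatorname{div}\phi=\operatorname{sgn}w-(\operatorname{sgn}w)_R,\qquad\|\nabla\phi\|_{L^r}\lesssim1.$$
By Morrey's inequality $\|\phi\|_{\alpha,R}\lesssim1$. Since $w\in W^{1,1}(R)$, (11) gives
$$\int_R|w|=-\int_R\phi\cdot\nabla w\lesssim\beta.$$

The reverse Hölder inequality for $\mu$ gives a structural $s\in(0,1)$ with $\int_R\mu^{1/(1-s)}\lesssim1$. Hence $\int_R|w|^s\mu\lesssim\beta^s$. By (F1), $\sup_{\frac34R}|w|\lesssim\beta$, and Caccioppoli's inequality gives $\int_{\frac12R}|\nabla w|^2\mu\lesssim\beta^2$. Combining this with (7), we get for $k\ge2$

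$$\sum_{R'\in\mathcal D_k(R),\ R'\subset\frac12R}|R'|\,\|F_{R',\xi}\|_{R'}^2\lesssim\beta^2+\delta_k^2. \tag{13}$$

**Step 4: conclusion.** For this $\xi$, identity (4) on $R'$ reads

$$p\cdot((B-A)F)_{R'}=\langle F_{R',\xi},F\rangle_{R'}\qquad(F\in\mathcal S(R')). \tag{14}$$

Let $F\in\mathcal S(R)$ and let $p$ run through a basis. Then (13), (14) and Cauchy–Schwarz give
$$\sum_{R'\in\mathcal D_k(R),\ R'\subset\frac12R}\Big|\int_{R'}(A-B)F\Big|\lesssim(\beta+\delta_k)\|F\|_R.$$
By (10), $B$ satisfies (b).

Next take one $R'\in\mathcal D_2(R)$ inside $\frac12R$, and put $F=G_{R',p}$ in (14). By (12) and (13), $Bp\cdot p\ge c-C\beta$. If $\beta\le c/(2C)$, set $B_R=B$. Otherwise set $B_R=\mathrm{Id}$, for which (b) follows from (3). In both cases (a) holds. ∎

## 4. A lower bound for elliptic measure

Fix the standard dyadic grid $\mathcal D$ of $\mathbb R^d$. Write $V\sim W$ if the closures of $V$ and $W$ meet. For $W\in\mathcal D$ put
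$$\gamma_W=\sum\big\{\beta(3V):V\in\mathcal D,\ V\sim W,\ \tfrac12\ell(W)\le\ell(V)\le4\ell(W)\big\}.$$

Every cube $3V$ is a dyadic child of a cube $3V'$ with $V'\in\mathcal D$, because every integer has the form $2j$ or $2j+3$. So the cubes $3V$ near a given cube $R$, of size $\lesssim\ell(R)$, descend from boundedly many cubes of size $\approx\ell(R)$. Theorem 3.1(d) therefore gives

$$\sum_{W\in\mathcal D,\ W\subset R}\gamma_W^2|W|\lesssim|R|\qquad\text{for every cube }R. \tag{15}$$

Let $\mathcal W_h$ be the maximal cubes $W\in\mathcal D$ in $\Omega_h$ with $\operatorname{dist}(W,\partial\Omega_h)\ge16\ell(W)$. They tile $\Omega_h$ and satisfy $\operatorname{dist}(W,\partial\Omega_h)<33\ell(W)$. The side lengths of touching cubes differ by a factor of at most 2.

**Lemma 4.1.** *If $W,W'\in\mathcal W_h$ and $W\sim W'$, then $|B_{3W}-B_{3W'}|\lesssim\gamma_W\mu_W$.*

*Proof.* Let $V$ be the parent of the larger of the two cubes, or of either if their sizes agree. Then $V\sim W$ and $3W\subset3V$. Choose a smooth bump $\phi\ge0$ at scale $\ell(W)$, supported in $\frac32W\cap\frac32V$, with $\int\phi=|W|$.

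Given a unit vector $e$, take $F\in\mathcal S(3V)$ from Theorem 3.1(c). Then $|\int\phi F-|W|e|\lesssim\gamma_W|W|$. Applying (b) in both $3W$ and $3V$ gives
$$\Big|(B_{3W}-B_{3V})\int\phi F\Big|\lesssim\gamma_W\mu_W|W|.$$
Hence $|B_{3W}-B_{3V}|\lesssim\gamma_W\mu_W$. The same argument applies to $W'$, since $\beta(3W')\le\gamma_W$. ∎

For a cube $Q\subset\mathbb R^n$, let $\mathcal W_h(Q)$ consist of those $W\in\mathcal W_h$ for which $3W$ meets $2Q\times(h,h+\ell(Q))$. Put
$$\Gamma(Q,h)=\frac1{|Q|}\sum_{W\in\mathcal W_h(Q)}\gamma_W^2\,\ell(W)^n.$$

**Proposition 4.2.** *For every $h$, every cube $Q$, and every Borel set $E\subset Q$ with $|E|>0$,*
$$\omega_h^{X_{Q,h}}(E)\ge\exp\Big(-C\,\frac{|Q|}{|E|}\,\big(1+\Gamma(Q,h)\big)\Big).$$

*Proof.* Translate and rescale, together with the grid, so that $h=0$ and $\ell(Q)=1$. Let $u\ge1$ be a solution in $\Omega_0$ and put $v=\log u\ge0$. We claim that, for $0<\varepsilon<\frac14$,

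$$\int_Qv(x,\varepsilon)\,dx\lesssim1+v(X_{Q,0})+\Gamma(Q,0). \tag{16}$$

This implies the proposition. Indeed, let $U\supset E$ be open, put $m=\omega_0^{X_{Q,0}}(U)>0$, and take $u(X)=1+\omega_0^X(U)/m$. Then $u(X_{Q,0})=2$. By (F3), $u(x,\varepsilon)\to1+1/m$ for $x\in U$. Fatou's lemma gives $|E|\log(1/m)\lesssim1+\Gamma(Q,0)$, and we conclude by outer regularity.

**Setup.** In sums over $W$ write $\ell=\ell(W)$, and put
$$g_W=\ell\,\mu_W^{-1/2}\|\nabla v\|_{3W}.$$
By the Harnack and Caccioppoli inequalities, $g_W\lesssim1$. By (3),

$$\int_{3W}\big(|\nabla v|+\mu_W^{-1}|A\nabla v|\big)\lesssim\ell^ng_W. \tag{17}$$

Take a smooth partition of unity $(\chi_W)_{W\in\mathcal W_0}$ with $\operatorname{supp}\chi_W\subset\frac98W$ and $|\nabla\chi_W|\lesssim1/\ell$. Write the last row of $\sum_W\chi_WB_{3W}$ as $b\,(\mathbf c,1)$, with $b$ scalar and $\mathbf c\in\mathbb R^n$. By Theorem 3.1(a) and Lemma 4.1, on $W$ we have

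$$b\approx\mu_W,\qquad|\mathbf c|\lesssim1,\qquad|\nabla b|/b+|\nabla\mathbf c|\lesssim\gamma_W/\ell. \tag{18}$$

Choose a smooth cutoff $\psi(x,t)=\psi_1(x)\psi_2(t)$ with values in $[0,1]$ and bounded gradient. We require $\psi_1=1$ on $Q$, $\operatorname{supp}\psi_1\subset2Q$, $\psi_2=1$ on $[0,\frac12]$, and $\psi_2=0$ on $[\frac34,\infty)$. Put $\psi_W=\inf_{3W}\psi$, so that $\psi\le\psi_W+C\ell$ on $3W$.

Let $\tau=(t-\varepsilon)_+$. Testing $Lu=0$ with $\tau\psi/(bu)$ gives

$$\int\frac{\tau\psi}b\,A\nabla v\cdot\nabla v=\int A\nabla v\cdot\nabla\Big(\frac{\tau\psi}b\Big)=T_1+T_2+T_3+T_4, \tag{19}$$

where
$$T_1=\int\tau\,A\nabla v\cdot\nabla\frac\psi b,\qquad T_2=\sum_W\int_{t>\varepsilon}\frac{\chi_W\psi}{bu}\,e_d\cdot(A-B_{3W})\nabla u,$$
$$T_3=\int_{t>\varepsilon}\psi\,\mathbf c\cdot\nabla_xv,\qquad T_4=\int_{t>\varepsilon}\psi\,\partial_tv.$$

Let $\sum'$ denote the finite sum over those $W\in\mathcal W_0(Q)$ with $3W\subset\{t>2\varepsilon\}$. On these cubes $3W$ we have $\tau\approx\ell$, and they have bounded overlap. So the left side of (19) is at least $c\sum'\ell^n\psi_Wg_W^2$.

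Call the other cubes of $\mathcal W_0(Q)$ for which $3W$ meets $\{t>\varepsilon\}$ *bottom cubes*. They have $\ell\approx\varepsilon$, so the sum of $\ell^n$ over them is $O(1)$. Also $\sum_{\mathcal W_0(Q)}\ell^{n+1}\lesssim1$.

**The term $T_1$.** By (17) and (18), the contribution of $W$ is at most a constant times

$$\ell^n(\ell+\psi_W\gamma_W)\,g_W. \tag{20}$$

**The term $T_2$.** A bottom cube contributes $O(\ell^n)$, by (17). For a cube in $\sum'$, put $u_W=\inf_{3W}u$. The Harnack and Hölder estimates give
$$\Big\|\frac{\chi_W\psi}{bu}\Big\|_{\alpha,3W}\lesssim\frac{\psi_W+\ell}{\mu_Wu_W},\qquad\|\nabla u\|_{3W}\lesssim\frac{u_W\,\mu_W^{1/2}g_W}\ell.$$
By Theorem 3.1(b), its contribution is again bounded by (20).

**The term $T_3$.** The field $\big(\partial_t(\tau\psi\mathbf c),\,-\operatorname{div}_x(\tau\psi\mathbf c)\big)$ is bounded, divergence free, and compactly supported in $\Omega_0$. Pairing it with $\nabla v$ gives
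$$T_3=\int\tau\,\big[\operatorname{div}_x(\psi\mathbf c)\,\partial_tv-\partial_t(\psi\mathbf c)\cdot\nabla_xv\big].$$
By (17) and (18), the contribution of $W$ is bounded by (20).

**The term $T_4$.** Integrate by parts in $t$. Use $v\ge0$, and Harnack's inequality on the support of $\partial_t\psi$. This gives
$$T_4\le-\int_Qv(x,\varepsilon)\,dx+C\big(1+v(X_{Q,0})\big).$$

Inserting these bounds in (19), we obtain
$$\int_Qv(x,\varepsilon)\,dx\le C\big(1+v(X_{Q,0})\big)+{\sum}'\ell^n\psi_W\big(C\gamma_Wg_W-c\,g_W^2\big).$$
Since $C\gamma g-cg^2\le C^2\gamma^2/(4c)$, this proves (16). ∎

## 5. Proofs of Theorem A and Corollary B

Normalize $\ell(R_0)=1$ and $h_0=0$, and write $\omega_h=\omega_h^{X_0}$. By (F2), for $0\le h'<h\le1$,

$$\omega_{h'}(E)=\int\omega_{h'}^{(y,h)}(E)\,d\omega_h(y). \tag{21}$$

Together with (F3), this shows that $h\mapsto\omega_h$ is weakly continuous.

**Lemma 5.1.** *If $Q\times I\subset R_0$ is a cube, then $\omega_h(Q)\approx\omega_{h'}(Q)$ for all $h,h'\in I$.*

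*Proof.* Let $h'<h$ and $Q_j=2^jQ$. Choose $j_0\ge0$ with $1\le\ell(Q_{j_0})<2$. By (21), (F3) and (F4),

$$\omega_{h'}(Q_j)\gtrsim\omega_h(\tfrac12Q_j)\gtrsim\omega_h(Q_j)\qquad(0\le j\le j_0). \tag{22}$$

The case $j=0$ is one of the two required inequalities.

For the other, let $j\le j_0$ and $y\notin4Q_j$. Apply (F4) to $Q\subset Q_j$ with the poles $(y,h)$ and $X_0$, and then apply (F3):
$$\omega_{h'}^{(y,h)}(Q)\approx\omega_{h'}^{(y,h)}(Q_j)\,\frac{\omega_{h'}(Q)}{\omega_{h'}(Q_j)}\lesssim2^{-\alpha j}\,\frac{\omega_{h'}(Q)}{\omega_{h'}(Q_j)}.$$
Let $m\le j_0$. Use this bound in (21) on $8Q_j\setminus4Q_j$ for $m\le j<j_0$, and on $\mathbb R^n\setminus4Q_j$ for $j=j_0$. Each of these sets has $\omega_h$-measure $\lesssim\omega_{h'}(Q_j)$. For $j<j_0$ this follows from doubling and (22). For $j=j_0$ it follows from $\omega_{h'}(Q_{j_0})\gtrsim1$. Hence
$$\omega_{h'}(Q)\le\omega_h(4Q_m)+C2^{-\alpha m}\,\omega_{h'}(Q).$$
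Fix a structural $m$ with $C2^{-\alpha m}\le\frac12$. If $m\le j_0$, doubling gives $\omega_{h'}(Q)\lesssim\omega_h(Q)$. If $m>j_0$, then $\ell(Q)\approx1$ and both quantities are $\approx1$. ∎

**Proof of Theorem A.** Define a Borel measure on $R_0$ by
$$\nu(E)=\int_0^1\omega_h(E_h)\,dh,\qquad E_h=\{x:(x,h)\in E\}.$$

Let $R=Q\times I\subset R_0$ be a cube. A given $W\in\mathcal D$ belongs to $\mathcal W_h$ only for $h$ in an interval of length at most $17\ell(W)$. If $W\in\mathcal W_h(Q)$ with $h\in I$, then $W\subset CR$. So (15) gives

$$\int_I\Gamma(Q,h)\,dh\lesssim\frac1{|Q|}\sum_{W\subset CR}\gamma_W^2|W|\lesssim|I|. \tag{23}$$

Suppose that $E\subset R$ and $|E|\ge\eta|R|$. Then $|E_h|\ge\eta|Q|/2$ for a set of $h\in I$ of measure at least $\eta|I|/2$. By (23), we also have $\Gamma(Q,h)\le C/\eta$ on a subset of measure at least $\eta|I|/4$. For these $h$, Proposition 4.2, (F4) and Lemma 5.1 give
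$$\omega_h(E_h)\gtrsim e^{-C/\eta^2}\omega_h(Q)\approx e^{-C/\eta^2}\,\frac{\nu(R)}{|I|}.$$
Integrating in $h$ gives $\nu(E)\gtrsim\eta\,e^{-C/\eta^2}\nu(R)$.

By (F5), $d\nu=K\,dx\,dh$ with $K\in A_\infty(R_0)$. Since $\nu(R_0)\approx1$, estimate (2) follows. Now test this identity against products $f(x)g(h)$, with $f$ in a countable dense subset of $C_c(Q_0)$. It follows that $d\omega_h=K(\cdot,h)\,dx$ on $Q_0$ for almost every $h\in(0,1)$. By (2), $K>0$ almost everywhere.

Finally, exhaust $\mathbb R^d$ by countably many cubes $R_0$. By Harnack's inequality, null sets do not depend on the pole. ∎

**Proof of Corollary B.** The class (1) is invariant under bi-Lipschitz changes of variables. So for each bi-Lipschitz map $\Phi$ of $\mathbb R^d$, the conclusion holds in $\Phi(\Omega_h)$ for almost every $h$. By the comparison principle [CFMS, FJK], two Lipschitz domains that coincide in a ball have the same elliptic null sets there.

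Away from their centre, the balls of radius $r$ coincide locally with $\Phi(\Omega_{-r})$ for a bi-Lipschitz diffeomorphism $\Phi$. Countably many such charts suffice, and this proves part 2.

For part 1, cover the boundary of the domain $D$ by finitely many balls in which, after a rotation, $D$ coincides with a Lipschitz graph domain $\{t>\varphi(x)\}$. In the translated ball, $D+(z,h)$ coincides with $\Phi_z(\Omega_h)$, where $\Phi_z(x,t)=(x,t+\varphi(x-z))$. So the conclusion holds on that patch for every $z$ and almost every $h$. The set of good translations is Borel, since elliptic measure depends weakly continuously on the translation, by boundary Hölder continuity and the maximum principle. Fubini's theorem finishes the proof. ∎

## 6. Proof of Theorem C(1)

Here constants may also depend on the bound in $(\mathrm C_1)$. By Proposition 4.2, (F4) and (F5), it suffices to prove that $\sup_Q\Gamma(Q,0)<\infty$.

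**Carleson sequences.** For numbers $s_P\ge0$ indexed by the dyadic subcubes of a cube in $\mathbb R^n$, the *Carleson norm* is $\sup_P|P|^{-1}\sum_{P'\in\mathcal D(P)}s_{P'}|P'|$.

Replacing Lebesgue measure by a weight $w\in A_\infty$ gives an equivalent norm. To see this, suppose the norm is 1 for one of the two measures. Stop at the maximal cubes $P'$ with $\sum_{P'\subset P''\subset P}s_{P''}>M$. For large $M$, these cubes occupy at most half of $P$ in the other measure. The unstopped cubes contribute at most $M$ times the measure of $P$. Now iterate.

For a cube $P\subset\mathbb R^n$ put
$$\rho_P=\operatorname*{ess\,sup}_{y\in P}\ \sup\Big\{\frac{|A(y,s)-A(y,s')|}{\mu(y)}:\ s,s'\in[\tfrac12\ell(P),30\ell(P)]\Big\}.$$
Then $\rho_P|P|\lesssim\int_{\ell(P)/C}^{C\ell(P)}\int_{CP}a\,dx\,dt/t$. So $\rho$ has bounded Carleson norm, by $(\mathrm C_1)$.

**Stability of $J_R$.** Let $A$ and $A'$ satisfy (1), with $|A-A'|\le\epsilon\mu$ on $R$. Suppose that $u$ and $u'$ solve the two equations with the same boundary values. The energy estimate gives
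$$\|\nabla u-\nabla u'\|_R\lesssim\epsilon\min\big(\|\nabla u\|_R,\|\nabla u'\|_R\big).$$
So the orthogonal projections $\Pi,\Pi'$ onto the two solution spaces satisfy
$$\|\Pi-\Pi'\|\le\|(1-\Pi')\Pi\|+\|(1-\Pi)\Pi'\|\lesssim\epsilon.$$
Also $\|f_\xi-f'_\xi\|_R\lesssim\epsilon\mu_R^{1/2}|p|$. Therefore

$$|J_R(A)-J_R(A')|_R\lesssim\epsilon. \tag{24}$$

Since $\mu=\mu(x)$, this applies to vertical translates of a cube.

**A process on the boundary.** Put $J_P^\flat=J_{P\times(\ell(P),2\ell(P))}$. By (24), each child $P'\times I'$ of $P\times(\ell(P),2\ell(P))$ satisfies $|J_{P'\times I'}-J^\flat_{P'}|_P\lesssim\rho_P$. By (7), the family $J^\flat$ therefore satisfies the hypotheses of Lemma 3.2 in $\mathbb R^n$, with errors $C\rho_P$. So the associated quantities $\delta_k^\flat(P)^2$ have Carleson norm $\lesssim k^2$.

Now let $R=P\times I$ be any cube with $I\subset[\frac12\ell(P),30\ell(P)]$. For $R'=P'\times I'\in\mathcal D_k(R)$ with $k\ge0$, chaining through the intermediate heights and using (24) gives
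$$|J_{R'}-J^\flat_{P'}|_{P'}\lesssim\sum_{P'\subset P''\subset P}\rho_{P''}.$$
Also $|M|_P\lesssim(\mu_{P'}/\mu_P+\sigma_{P'}/\sigma_P)\,|M|_{P'}$ for every matrix $M$. Averaging over $R'$ gives
$$\operatorname{avg}_k|J_{R'}-J^\flat_{P'}|_P\lesssim r_k(P):=\sum_{w\in\{\mu,\sigma\}}\ \sum_{j=0}^k\ \sum_{P''\in\mathcal D_j(P)}\rho_{P''}\frac{w(P'')}{w(P)}.$$
The left side is also $O(1)$, by (6). Hence $\delta_k(R)^2\lesssim\delta_k^\flat(P)^2+r_k(P)$.

For fixed $w$ and $j$, the innermost sum has $w$-Carleson norm at most that of $\rho$. So $r_k$ has Carleson norm $\lesssim k$ for $k\ge1$. Summing in $k$, we find that
$$P\mapsto\sup_I\beta(P\times I)^2$$
has bounded Carleson norm, where the supremum is over the intervals $I$ above.

If $W\in\mathcal W_0$, every cube $3V$ in the definition of $\gamma_W$ has this form $P\times I$. Its base $P$ is the triple of a dyadic cube, and each such $P$ arises from boundedly many $W$. As in the proof of (15), it follows that $\Gamma(Q,0)\lesssim1$. ∎

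## 7. Counterexamples

In this section $\mu\equiv1$.

The map $z\mapsto z+\frac i2e^{iz}$ has derivative with real part at least $\frac12$ in the upper half-plane. It maps that half-plane conformally onto the region above the curve $s\mapsto(s-\frac12\sin s,\ \frac12\cos s)$. This curve is the graph of a smooth $2\pi$-periodic function $\varphi$.

Let $A_*(x_1)$ be the matrix obtained by pulling back the Laplacian under $(x,t)\mapsto(x,t+\varphi(x_1))$. It is smooth, symmetric, periodic and independent of $t$. The imaginary part of the inverse conformal map pulls back to a positive $A_*$-solution $U_*$ in $\Omega_0$ that vanishes on the boundary. Its inward conormal derivative is $ds/dx_1=(1-\frac12\cos s)^{-1}$, which is not constant.

**Lemma 7.1.** *Let $A$ be symmetric and uniformly elliptic. Suppose there are $r_k\to0$ and sets $T_k\subset(0,\infty)$, with $\mathbf 1_{T_k}\to1$ in $L^1_{\rm loc}(0,\infty)$, such that*
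$$A(x,h+r_kt)=A_*(x_1/r_k)\qquad(x\in\mathbb R^n,\ t\in T_k).$$
*Then $\omega_h\perp dx$.*

*Proof.* Suppose not, and fix a pole $X_0$. By Lebesgue differentiation there are $y\in\mathbb R^n$ and $0<\kappa<\infty$ such that $r^{-n}\omega_h^{X_0}(y+r\,\cdot)\to\kappa\,dx$ weakly as $r\to0$.

Let $G$ be the Green function of $\Omega_h$ with pole $X_0$, and put $U_k(x,t)=r_k^{-1}G(y+r_kx,h+r_kt)$. We use the classical boundary estimates of [CFMS] and [K, Ch. 1]. The estimate $G(X_{Q,h})\approx\ell(Q)^{1-n}\omega_h^{X_0}(Q)$ gives $U_k(0,1)\approx\kappa$ for large $k$.

By the Carleson, Harnack, Hölder and Caccioppoli estimates, a subsequence of $U_k$ converges uniformly, and weakly in $W^{1,2}$, on bounded subsets of $\Omega_0$. The limit $U$ is positive and vanishes on the boundary. We may also assume that $y_1/r_k\to\vartheta$ modulo $2\pi$. The rescaled coefficients then converge boundedly, and locally in measure, to $A_*(\cdot+\vartheta)$.

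For test functions $\Phi$ supported away from $X_0$,
$$-\int_{\Omega_h}A\nabla G\cdot\nabla\Phi=\int\Phi(\cdot,h)\,d\omega_h^{X_0}.$$
Rescale this identity and pass to the limit. It shows that $U$ is an $A_*(\cdot+\vartheta)$-solution with constant conormal derivative $\kappa$.

By the boundary Harnack principle, positive solutions vanishing on $\partial\Omega_0$ are unique up to a factor. So $U$ is a multiple of a translate of $U_*$, whose conormal derivative is not constant. This is a contradiction. ∎

**Proof of Theorem C(2).** Take $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Put $r_k=\exp(-10^k)$ and $\zeta_k(t)=\zeta(2^{-k}\log(t/r_k))$. These functions have disjoint supports. Define
$$A(x,t)=\mathrm{Id}+\sum_{k\ge1}\zeta_k(t)\big(A_*(x_1/r_k)-\mathrm{Id}\big).$$
Lemma 7.1 gives $\omega_0\perp dx$. The support of $\zeta_k$ has logarithmic length $\lesssim2^k$, and $t|\partial_tA|\lesssim2^{-k}$ on it. So for $q>1$,
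$$\int_0^\infty\sup_xa(x,t)^q\,\frac{dt}t\lesssim_q\sum_k2^{-k(q-1)}<\infty.\qquad∎$$

**Proof of Proposition D.** (1) Let $H_k$ be the $kr_k$-neighbourhood of $H$. Since $H$ is compact and null, we can choose $r_k\downarrow0$ inductively so that $H_{k+1}\subset H_k$ and $|H_{k+1}|\le r_k/k$. Put $A(x,t)=A_*(x_1/r_k)$ for $t\in H_k\setminus H_{k+1}$, and $A=\mathrm{Id}$ elsewhere. For each $h\in H$, Lemma 7.1 applies with $T_k=\{t\in(0,k):h+r_kt\notin H_{k+1}\}$.

(2) Let $A_0$ be the matrix from part 1 for $H=\{0\}$, and let $(h_j)$ enumerate the rationals. Let $Q$ be a unit cube, and choose $x_j$ so that the cubes $4Q+x_j$ are disjoint. Put $A(x,t)=A_0(x-x_j,t-h_j)$ for $x\in4Q+x_j$, and $A=\mathrm{Id}$ elsewhere.

Suppose that $\omega_h\in A_\infty$ for some $h$. Consider the $A_0$-elliptic measures of $\Omega_{h-h_j}$ for $|h-h_j|<1$, with a fixed pole. By the comparison principle, their densities are bounded in $L^{1+\theta}(Q)$ for some $\theta>0$. Let $h_j\to h$ along a subsequence. By weak continuity, the $A_0$-elliptic measure of $\Omega_0$ is absolutely continuous on $Q$. This contradicts part 1. ∎
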